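\documentclass[aps,amssymb,amsmath,tightenlines,nofootinbib]{revtex4}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\Lb}{\bar L}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Nonlinear Stability and Final Fate of Spherically Symmetric Boson Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the late-time dynamics of general relativistic boson stars in spherical symmetry. The matter is a free massive complex scalar field together with a massless real one. For this model Lai and Choptuik found numerically that subcritical evolutions do not disperse, but oscillate about a stable star. We prove two results of this kind that hold for infinite time. The first is nonlinear orbital stability. If the second variation of a star's mass at fixed charge is positive modulo phase, then nearby data give solutions that exist for all time, form no black hole, and stay near the star. We prove this positivity for stars of small mass, and show that it persists along their branch until a static zero mode appears. The second result needs no smallness. If an evolution stays uniformly away from horizon formation and its charge exceeds its final Bondi mass, it retains a core for ever. We bound the core mass explicitly, by a quantity of the order of the cube root of the binding energy. The main new tool is a time-independent bound on the second derivatives of incoming radiation, which uses no decay of the solution.
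\end{abstract}

\maketitle

\section{Introduction}

A one-parameter family of initial data for the Einstein equations may pass from {\em subcritical} members, whose evolution stays regular, to {\em supercritical} ones, which form a black hole. The dynamics near the dividing value displays what are known as critical phenomena~\cite{choptuik,review}. For a massive complex scalar field the transition can be of Type~I, with an unstable boson star~\cite{kaup} as the threshold solution. Our subject is what happens at late times on the subcritical side.

Hawley and Choptuik~\cite{hawley} expected such evolutions to disperse. Lai and Choptuik~\cite{lai} drove stars to the threshold with a massless pulse, followed them for much longer, and found large oscillations about a stable star. They also saw indications that the oscillating state may later collapse. Since a simulation covers a finite time, two questions remain:
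\begin{enumerate}
\item Does a configuration close to a stable star remain close to it for ever, or can it eventually form a black hole?
\item When the oscillations are large, can the star leak away to infinity over very long times?
\end{enumerate}
We begin by recalling what is known about them.

First, the evidence in general relativity comes from numerical evolutions and from linear theory. The existence of boson stars was proved by Bizo\'n and Wasserman~\cite{bizon}. Mode calculations place the onset of radial instability at the star of maximum mass~\cite{gleiser,leepang}. Evolutions support this, and relate migration or dispersal of unstable stars to the sign of the binding energy~\cite{seidel,guzman}. See~\cite{liebling,marks} for a review and for recent work.

Second, nonlinear stability has been proved when gravity is Newtonian. This was done for the Schr\"odinger--Poisson system by Cazenave and Lions~\cite{cazenave}, for its multi-field version by Ch\'avez Nambo and Sarbach~\cite{sarbach}, and for the semi-relativistic Hartree equation by Fr\"ohlich, Jonsson and Lenzmann~\cite{fjl}. These models have no black holes.

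Third, the global regularity theorems for the Einstein--Klein--Gordon system~\cite{lefloch,ionescu} treat small, localized data whose evolution decays, so they exclude every star. Global evolution in spherical symmetry has also been studied by LeFloch, Mena and Nguyen~\cite{lmn}, who extend Christodoulou's generalized solutions to massive fields.

Fourth, for collisionless matter it is known that complete dispersal requires nonpositive binding energy~\cite{andreasson,ames}. Applied to a boson star, this comparison of mass and particle number retains only an amount of matter equal to the binding energy, which is a few percent of the total.

In this paper we answer the first question by proving nonlinear orbital stability, including global existence (Theorem~\ref{th:stab}). The only hypothesis on the star is the usual energy criterion for linear stability, and the star need not be weakly gravitating. We verify the criterion for small masses and show that it can only be lost through a zero mode (Theorem~\ref{th:branch}). To our knowledge this is the first proof of nonlinear stability for a boson star in general relativity. We answer the second question for bound evolutions of any amplitude, with an explicit lower bound on the mass that remains (Theorem~\ref{th:core}).

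Conservation laws alone cannot settle the first question, because a narrow enough pulse of arbitrarily small energy forms a black hole. One must show that the star and the radiation around it never generate such a pulse, although they interact for an infinite time and need not decay. Proposition~\ref{prop} does this, and is the heart of the paper.

Section~\ref{sec:form} sets out the model (\ref{sec:model}) and the initial value problem (\ref{sec:ivp}). Section~\ref{sec:results} contains the results: the control of short wavelengths in~\ref{sec:reg}, the stability theorem in~\ref{sec:stab}, the bound on the core in~\ref{sec:core}, and the analysis of the stable branch in~\ref{sec:pert}. Section~\ref{sec:summary} is a summary. Proposition~\ref{prop} is proved in Appendices~\ref{app:ext}--\ref{app:loc}.

Newton's constant, the speed of light and the mass parameter of the complex field are all set to $1$. Dots and primes denote $\partial_t$ and $\partial_r$. Radial integrals without limits run over $(0,\infty)$.

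\section{Mathematical Formulation}
\label{sec:form}

\subsection{The model}
\label{sec:model}

We use the model of~\cite{lai}. The complex field $\phi_1+i\phi_2$ and the massless field $\phi_3$ are collected in a vector $\phi=(\phi_1,\phi_2,\phi_3)$, and $P={\rm diag}(1,1,0)$ projects onto the massive part. The field equations are
\begin{equation}
\nabla^\mu\nabla_\mu\phi=P\phi,\qquad
G_{\mu\nu}=8\pi\Big[\nabla_\mu\phi\cdot\nabla_\nu\phi-\tfrac12 g_{\mu\nu}\big(\nabla^\lambda\phi\cdot\nabla_\lambda\phi+|P\phi|^2\big)\Big].
\end{equation}
We work in polar-areal coordinates,
\begin{equation}
ds^2=-\alpha^2dt^2+a^2dr^2+r^2d\Omega^2,\qquad a^{-2}=1-\frac{2m(t,r)}{r},
\end{equation}
with $m(t,0)=0$ and $\alpha(t,\infty)=1$, and define
\begin{equation}
b=\alpha a,\quad c=\frac{\alpha}{a},\quad \Phi=\phi',\quad \Pi=\frac{\dot\phi}{c},\quad s=|\Pi|^2+|\Phi|^2,\quad V=|P\phi|^2 .
\end{equation}
The wave equations, the Hamiltonian constraint and the slicing condition then read
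\begin{gather}
\dot\phi=c\Pi,\qquad \dot\Pi=r^{-2}(r^2c\Phi)'-bP\phi, \label{wave}\\
m'=2\pi r^2\big(s/a^2+V\big),\qquad b'=4\pi r s\,b. \label{constr}
\end{gather}
Equations (\ref{constr}) give the metric in terms of the matter:
\begin{gather}
b=e^{-I},\qquad I(r)=\int_r^\infty 4\pi \tilde r s\,d\tilde r,\qquad (bm)'=2\pi r^2b\,(s+V), \label{bm}\\
(rc)'=b\,(1-4\pi r^2V),\qquad c'=b\Big(\frac{2m}{r^2}-4\pi rV\Big). \label{cprime}
\end{gather}
From (\ref{wave}) and (\ref{constr}) we get $(b\dot m)'=4\pi(r^2c^2\,\Pi\cdot\Phi)'$, and hence the momentum constraint
\begin{equation}
\dot m=4\pi r^2c\,a^{-2}\,\Pi\cdot\Phi,\qquad\text{that is,}\qquad \dot a/\alpha=4\pi r\,\Pi\cdot\Phi . \label{mom}
\end{equation}
The remaining Einstein equation follows from the Bianchi identity. The ADM mass and the charge,
\begin{equation}
M=\int 2\pi r^2(s+V)\,e^{-I}dr,\qquad Q=\int 4\pi r^2(\phi_2\Pi_1-\phi_1\Pi_2)\,dr, \label{MQ}
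\end{equation}
are conserved. (This form of $M$ is the familiar reduced Hamiltonian of spherical symmetry~\cite{bcmn}.) We call $|Q|-M$ the binding energy.

We also need characteristic variables of the kind used in~\cite{christodoulou,malec}. With $\psi=r\phi$, let
\begin{equation}
A=r\Pi+\psi',\qquad B=r\Pi-\psi',\qquad X=A',\qquad Y=B'.
\end{equation}
Thus $A$ is incoming and $B$ is outgoing, $A-\phi=r(\Pi+\Phi)$ and $B+\phi=r(\Pi-\Phi)$. Equation (\ref{wave}) becomes
\begin{equation}
\dot A-cA'=c'(A-\phi)-bP\psi,\qquad \dot B+cB'=-c'(B+\phi)-bP\psi . \label{AB}
\end{equation}
At the origin $A=-B$ and $X=Y$. Since $(r\Pi)'=(X+Y)/2$ and $(r^2\Phi)'=r(X-Y)/2$,
\begin{equation}
\sqrt{s(r)}\le\frac1r\int_0^r\big(|X|+|Y|\big)\,d\tilde r . \label{avg}
\end{equation}

\subsection{The initial value problem}
\label{sec:ivp}

A {\em state} is a pair $z=(\phi,\Pi)$ of smooth radial functions on $\mathbb R^3$ that are square integrable together with all their derivatives. It is {\em admissible} if the function $m$ given by (\ref{bm}) satisfies $2m/r<1$. An admissible state launches a unique local solution in this class (App.~\ref{app:loc}). We measure states by
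\begin{equation}
\|z\|^2=\int 4\pi r^2(s+V)\,dr,\qquad
E(z)=\int\big(|X|^2+|Y|^2\big)dr=\frac1{2\pi}\int_{\mathbb R^3}\big(|\Delta\phi|^2+|\nabla\Pi|^2\big)d^3x .
\end{equation}
The first is the flat energy norm. The second involves one more derivative. Neither contains a spatial weight.

If $1-2m/r\ge\nu>0$, then (\ref{constr}) gives $\|z\|^2\le 2M/\nu$. For every state, the Cauchy--Schwarz and Hardy inequalities give
\begin{equation}
r|\phi|^2\le\frac{\|z\|^2}{4\pi},\qquad |P\psi|^2\le\frac{\|z\|^2}{4\pi},\qquad \int|\phi|^2dr\le\frac{\|z\|^2}{\pi}. \label{basic}
\end{equation}

A {\em boson star} is a nonzero admissible solution with $\phi_3=0$ and $\phi_1+i\phi_2=\phi_0(r)e^{-i\omega t}$, where $\phi_0$ is real and $0<\omega<1$. Its quantities carry the subscript $0$. In complex notation its initial state is $z_0=(\phi_0,-i\omega\phi_0/c_0)$, and
\begin{equation}
-r^{-2}(r^2c_0\phi_0')'+(b_0-\omega^2/c_0)\,\phi_0=0. \label{static}
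\end{equation}
The distance of a state from the orbit of the star is
\begin{equation}
d(z)=\min_\theta\|z-e^{i\theta}z_0\| .
\end{equation}

For $z=z_0+\zeta$, split $s$, $V$, $I$, $Q$ and $\sigma\equiv s+V$ into parts of degree $0$, $1$ and $2$ in $\zeta$, so that $s=s_0+s_1+s_2$, and so on. By (\ref{bm}) and an integration by parts, $\int 2\pi r^2b_0\sigma_0I_k\,dr=\int4\pi r\,b_0m_0s_k\,dr$. The first variation of $M$ is therefore $\int2\pi r^2(c_0s_1+b_0V_1)\,dr$, which equals $\omega Q_1(\zeta)$ by (\ref{static}). So the star is a critical point of $S=M-\omega Q$. The quadratic term of $S$ is
\begin{equation}
H(\zeta)=\int2\pi r^2\Big[c_0s_2+b_0V_2-b_0\sigma_1I_1+\tfrac12b_0\sigma_0I_1^2\Big]dr-\omega Q_2(\zeta). \label{H}
\end{equation}
We call the star {\em energetically stable} if, for some $k_0>0$,
\begin{equation}
H(\zeta)\ge k_0\|\zeta\|^2\quad\text{on}\quad{\cal T}=\{\zeta:\ Q_1(\zeta)=0,\ \zeta\perp iz_0\}. \label{coer}
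\end{equation}
Here $\zeta$ ranges over the real Hilbert space defined by $\|\cdot\|$. This is a condition on linear perturbations only.

\section{Results}
\label{sec:results}

\subsection{Control of short wavelengths}
\label{sec:reg}

Our basic estimate says that a mild bound near the centre implies a stronger one, with a constant that does not grow in time.

\begin{proposition}\label{prop}
Given $\bar M>0$ and $0<\nu<1$, there is $r_*\in(0,1]$ such that for each $r_1\in(0,r_*]$ and $E_0>0$ there is $E_1\ge E_0$ with the following property. Suppose that a solution on $0\le t<T$ has $M\le\bar M$ and $E(z(0))\le E_0$, and satisfies
\begin{equation}
1-2m/r\ge\nu\quad\text{for all }r,\qquad r^{3/2}s\le1\quad\text{for }r\le r_1. \label{boot}
\end{equation}
Then
\begin{equation}
\int_0^{r_1}\big(|X|^2+|Y|^2\big)dr\le E_1\qquad\text{for }0\le t<T. \label{E1}
\end{equation}
If $T$ is finite, the solution extends beyond $T$. The constant $E_1$ does not depend on $T$.
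\end{proposition}

The proof has three steps. Appendix~\ref{app:ext} bounds the incoming quantity $X$ in $L^2$ outside any fixed radius, for solutions of any mass. Appendix~\ref{app:int} shows that short waves leave the central region faster than they can be amplified there. Appendix~\ref{app:loc} gives the extension. No uniform bound on the total $E(z(t))$ is claimed or needed, since outgoing waves that have left the centre do no harm.

\subsection{Final fate of evolutions near a stable star}
\label{sec:stab}

\begin{theorem}\label{th:stab}
Let $z_0$ be an energetically stable boson star, or let $z_0=0$. For every $E_0>0$ there are positive constants $\delta_0$, $C$ and $\nu$ such that any state with
\[
E(z(0))\le E_0,\qquad d(z(0))\le\delta_0
\]
is admissible, its solution exists for all $t\ge0$, and
\begin{equation}
d(z(t))\le C\,d(z(0)),\qquad 1-2m/r\ge\nu,\qquad C^{-1}\le\alpha\le1 .
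\end{equation}
In particular no trapped sphere forms, and every outgoing radial light ray reaches $r=\infty$.
\end{theorem}

The perturbation may involve all three fields, so weak imploding pulses of the kind used in~\cite{hawley,lai} are included. It need not be small in its second derivatives. For $z_0=0$ the dependence of $\delta_0$ on $E_0$ is clearly necessary, because collapsing massless data can be rescaled to have arbitrarily small energy.

The proof combines Proposition~\ref{prop} with the Lyapunov argument of Weinstein and of Grillakis, Shatah and Strauss~\cite{weinstein,gss}. We give it for a star. For $z_0=0$ one takes $\omega=0$ and $H=\frac12\|\zeta\|^2$, and no constraints are needed.

{\em Expansion of the mass.} Let $\eta=I_2(0)=\int4\pi r s_2\,dr$. This quantity is not controlled by $\|\zeta\|$. We claim that when $\|\zeta\|,\eta\le1$,
\begin{equation}
|S(z_0+\zeta)-S(z_0)-H(\zeta)|\le C\big(\|\zeta\|+\eta\big)\|\zeta\|^2. \label{taylor}
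\end{equation}
Indeed $0\le I_2\le\eta$, and $|I_1|\le C\|\zeta\|$ because $\int s_0\,dr<\infty$. Also $\int_0^r\tilde r^2\sigma_0\,d\tilde r\le C\min(r^3,1)$, so $\int_0^r\tilde r^2|\sigma_1|\,d\tilde r\le Cr\|\zeta\|$ by Cauchy--Schwarz. Exchanging the order of integration then gives
\[
\int r^2\sigma_0I_2\,dr\le C\|\zeta\|^2,\qquad \int r^2|\sigma_1|I_2\,dr\le C\|\zeta\|^3 .
\]
On expanding $e^{-I_1-I_2}$ in (\ref{MQ}), the terms beyond second order are bounded by a constant times
\[
\int r^2\Big[\sigma_2\big(|I_1|+I_2\big)+|\sigma_1|\big(I_2+I_1^2\big)+\sigma_0\big(|I_1|I_2+I_2^2+|I_1|^3\big)\Big]dr .
\]
As $Q$ is exactly quadratic, (\ref{taylor}) follows.

Given $z$, rotate its phase so that $\zeta=z-z_0$ has $\|\zeta\|=d(z)$. Then $\zeta\perp iz_0$. Since $z_0\perp iz_0$ and $Q_1(z_0)=2Q(z_0)\ne0$, subtracting $Q_1(\zeta)z_0/Q_1(z_0)$ from $\zeta$ gives an element of $\cal T$. Hence (\ref{coer}) implies $H(\zeta)\ge\frac12k_0\|\zeta\|^2-CQ_1(\zeta)^2$. Write $\Delta S=S(z)-S(z_0)$ and $\Delta Q=Q(z)-Q(z_0)=Q_1(\zeta)+O(\|\zeta\|^2)$. Then (\ref{taylor}) shows that, whenever $d(z)$ and $\eta$ are small enough,
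\begin{equation}
C^{-1}d(z)^2\le|\Delta S|+(\Delta Q)^2\le C\,d(z)^2 . \label{lyap}
\end{equation}
The middle expression is conserved.

{\em Choice of constants.} Take $\bar M=M(z_0)+1$, and $\nu>0$ with $1-2m_0/r\ge3\nu$. As $b$ increases with $r$, (\ref{bm}) gives $m\le\int_0^r2\pi\tilde r^2(s+V)\,d\tilde r$. By (\ref{basic}), a state with $d(z)\le1$ and $r^{3/2}s\le1$ for $r\le r_1\le1$ therefore has $2m/r\le C_0\sqrt r$ there, where $C_0$ depends only on $z_0$. Fix $r_1\le r_*$ so small that $C_0\sqrt{r_1}\le1-2\nu$ and $r^{3/2}s_0\le1/8$ for $r\le r_1$. Let $E_1$ be given by Proposition~\ref{prop}.

{\em Interpolation.} Let $z$ satisfy (\ref{E1}), with $d=d(z)\le1$ and $\zeta=(\delta\phi,\delta\Pi)$ as above. The function $\vartheta=(r\,\delta\Pi,\,r\,\delta\phi')$ vanishes at $r=0$ and has $L^2(dr)$ norm at most $d$. We have $(r\Pi)'=(X+Y)/2$ and $(r\Phi)'=(X-Y)/2-\Phi$. So (\ref{avg}) and Hardy's inequality give $\int_0^{r_1}|\vartheta'|^2dr\le C_1$, with $C_1$ depending on $E_1$ and $z_0$. Consequently, for $r\le r_1$,
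\[
r^2s_2=|\vartheta|^2\le\min\big(C_1r,\ 2\sqrt{C_1}\,d\big)\le C\sqrt{r\,d},
\]
and so $\eta\le C\sqrt d+d^2/r_1$. It follows from (\ref{bm}) that $b\to b_0$ and $m\to m_0$ uniformly as $d\to0$. Since $s\le2s_0+2s_2$, there is $\delta_1>0$ such that (\ref{E1}) and $d\le\delta_1$ imply (\ref{lyap}), $M\le\bar M$, and
\begin{equation}
1-2m/r\ge2\nu\quad\text{for all }r,\qquad r^{3/2}s\le\tfrac12\quad\text{for }r\le r_1. \label{better}
\end{equation}

{\em Continuity in time.} If $\delta_0\le\delta_1/2$, the initial state satisfies (\ref{lyap}) and (\ref{better}), because $E_0\le E_1$. Let $[0,T)$ be the largest interval on which the solution exists and satisfies (\ref{boot}) and $d\le\delta_1$. On this interval Proposition~\ref{prop} gives (\ref{E1}), so (\ref{better}) and (\ref{lyap}) hold. Thus $d(z(t))\le Cd(z(0))$, which is at most $\delta_1/2$ if $\delta_0$ is small. If $T$ were finite, the solution would extend beyond $T$, and by continuity so would the inequalities that define $T$. Hence $T=\infty$. Finally, (\ref{boot}) bounds $I(0)$, so $b$, $c$ and $\alpha$ are bounded below. This proves Theorem~\ref{th:stab}.

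\subsection{Final fate of bound subcritical evolutions}
\label{sec:core}

We now drop all smallness assumptions. We call a solution {\em uniformly subcritical} if it exists for all $t\ge0$ and $1-2m/r\ge\nu$ for some $\nu>0$.

In the experiments of~\cite{lai} the massless pulse adds to $M$ and then escapes, so its energy should not be counted. By (\ref{constr}) and (\ref{mom}), along an outgoing light ray $\Gamma$, given by $dr/dt=c$,
\begin{equation}
\frac{dm}{dt}=2\pi r^2c\,\big(|\Pi+\Phi|^2/a^2+V\big)\ge0 . \label{flux}
\end{equation}
So $m$ tends along $\Gamma$ to a limit $M_\Gamma\le M$, the Bondi mass. The final Bondi mass is $M_\infty=\inf_\Gamma M_\Gamma$. Define the increasing function
\begin{equation}
G_\nu(m)=\nu\arcsin(m/\nu)-m=\frac{m^3}{6\nu^2}+O(m^5)\qquad(0\le m<\nu),
\end{equation}
and put $G_\nu(m)=+\infty$ for $m\ge\nu$.

\begin{theorem}\label{th:core}
For every uniformly subcritical solution and every $R>0$,
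\begin{equation}
\liminf_{t\to\infty}G_\nu\big(m(t,R)\big)\ge|Q|-M_\infty-\frac{3M_\infty^2}{\nu R}. \label{core}
\end{equation}
With $M$ in place of $M_\infty$, the same bound holds for $G_\nu(m(t,R))$ at every time. In particular a solution with $|Q|>M_\infty$ does not disperse.
\end{theorem}

As an illustration, take $|Q|-M_\infty=0.02$ and $\nu=0.7$. These values are of the size met near the maximum mass, $M\approx0.63$. Since $G_{0.7}(0.37)<0.02$, a mass of more than $0.37$ stays within a fixed radius at all late times. The direct comparison of mass and charge would retain only $0.02$.

{\em An inequality on one slice.} Let $Q(t,r)$ be the charge inside radius $r$. Write $m'=e_\Pi+e_\Phi+e_V$, where
\[
e_\Pi=2\pi r^2|\Pi|^2/a^2,\qquad e_\Phi=2\pi r^2|\Phi|^2/a^2,\qquad e_V=2\pi r^2V .
\]
Then $|Q'|\le2a\sqrt{e_Ve_\Pi}$ and $e_V'\ge2e_V/r-2a\sqrt{e_Ve_\Phi}$. For any Lipschitz function $h(r)\ge0$, with $\lambda=\sqrt{1+h^2}$,
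\begin{align}
|Q'|-(he_V)'&\le2a\sqrt{e_V}\big(\sqrt{e_\Pi}+h\sqrt{e_\Phi}\big)-(2h/r+h')e_V\nonumber\\
&\le\lambda(e_\Pi+e_\Phi)+\lambda a^2e_V-(2h/r+h')e_V\nonumber\\
&=\lambda m'+e_V\big[\lambda(a^2-1)-2h/r-h'\big]. \label{bog}
\end{align}
Suppose $m(R)<\nu$, since otherwise (\ref{slice}) below is trivial. On $[0,R]$ set
\[
\lambda_*=(1-m^2/\nu^2)^{-1/2},\qquad h_*=\lambda_*m/\nu,\qquad h=(1-r/R)\,h_*,
\]
and set $h=0$ for $r>R$. Note that $\lambda_*^2=1+h_*^2$, that $h_*$ is nondecreasing, and that $a^2-1\le2m/(\nu r)$. For $r<R$ we then have $\lambda\le\lambda_*$, $\lambda(a^2-1)\le2h_*/r$ and $h'\ge-h_*/R$, so the bracket in (\ref{bog}) is at most $3h_*/R$. For $r>R$ we have $\lambda=1$, and the bracket is at most $2m/(\nu R)$. Now integrate (\ref{bog}) from $0$ to any $r_e>R$, using $e_V\le m'$, $\int_0^m\lambda_*dm=\nu\arcsin(m/\nu)$ and $\int_0^mh_*dm\le m^2/\nu$. The result is
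\begin{equation}
|Q(t,r_e)|\le G_\nu\big(m(t,R)\big)+m(t,r_e)+\frac{3m(t,r_e)^2}{\nu R}. \label{slice}
\end{equation}
Letting $r_e\to\infty$ proves the statement with $M$.

{\em No charge escapes with the light rays.} To obtain (\ref{core}) we take $r_e$ on a ray $\Gamma$. It then suffices to show that $Q(t,r)\to Q$ along $\Gamma$. Away from the origin $c$ is bounded below, so $r\to\infty$ on $\Gamma$. By (\ref{wave}) and (\ref{flux}), along $\Gamma$,
\[
|dQ/dt|\le4\pi r^2c\sqrt V\,|\Pi+\Phi|\le a\,dm/dt .
\]
Hence the enclosed charge has a limit $Q_\Gamma$.

Let $\Gamma$ pass through $(t_0,r_0)$ with $r_0>0$, and let $\tilde\Gamma$ be the ray through $(t_0,\tilde r_0)$, where $\tilde r_0>r_0$. Since $|Q'|\le am'$, (\ref{flux}) shows that the charge outside $\tilde\Gamma$ never exceeds $\nu^{-1/2}[M-m(t_0,\tilde r_0)]$ in absolute value.

Along each ray between $\Gamma$ and $\tilde\Gamma$, (\ref{flux}) bounds $\int r^2V\,dt$, and then (\ref{cprime}) bounds $\int|c'|\,dt$. The Jacobian $\exp\int c'\,dt$ of the ray flow is therefore bounded, so $\iint r^2V\,dr\,dt$ over the strip between the two rays is finite. Along some sequence $t_n\to\infty$ the integral of $r^2V$ across the strip tends to zero. By Cauchy--Schwarz, so does the charge in the strip. Thus $|Q-Q_\Gamma|\le\nu^{-1/2}[M-m(t_0,\tilde r_0)]$, and $\tilde r_0\to\infty$ gives $Q_\Gamma=Q$. This proves Theorem~\ref{th:core}.

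The two theorems can be combined. Let $f$ be a complex radial Schwartz function, and take the data $\phi_1+i\phi_2=\epsilon^2f(\epsilon r)$, $\Pi_1+i\Pi_2=-i\epsilon^2f(\epsilon r)$, $\phi_3=\Pi_3=0$. Then $\|z\|$ and $E(z)$ tend to zero with $\epsilon$, and (\ref{MQ}) gives
\[
M-Q=\frac{\epsilon^3}{2}\left[\int|\nabla f|^2d^3x-\iint\frac{|f(x)|^2|f(y)|^2}{|x-y|}\,d^3x\,d^3y\right]+O(\epsilon^5).
\]
Suppose the bracket is negative and $\epsilon$ is small. By Theorem~\ref{th:stab} with $z_0=0$, and Theorem~\ref{th:core}, the solution {\em neither collapses nor disperses}, however far $f$ is from an equilibrium profile.

\subsection{Perturbation analysis of the stable branch}
\label{sec:pert}

It remains to decide which stars satisfy (\ref{coer}). Let $H(\cdot,\cdot)$ be the bilinear form of $H$. A {\em zero mode} is a nonzero $\zeta\in\cal T$ with $2H(\zeta,\cdot)=\delta\omega\,Q_1(\cdot)$ for some number $\delta\omega$. This equation is the linearization of the equilibrium condition $\delta M=\omega\,\delta Q$. A zero mode is thus a charge-preserving radial mode of zero frequency, other than a phase rotation.

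\begin{theorem}\label{th:branch}
(i) For all sufficiently small $\epsilon>0$ there is a nodeless boson star with $\omega^2=1-\epsilon^2$ and mass of order $\epsilon$ that is energetically stable.

(ii) Consider a path of boson stars along which $(z_0,\omega)$ is continuous in $H^2\times H^1\times(0,1)$. If one member is energetically stable and no member has a zero mode, then all members are energetically stable.
\end{theorem}

The calculations of~\cite{gleiser,leepang,hawley} find the first zero mode of the ground-state family at the maximum mass, where $\phi_0(0)\approx0.08$ in the present normalization. If this numerical finding is accepted, Theorem~\ref{th:stab} covers the whole stable branch. For the stars in (i) no numerical input is needed.

We use two published facts about the Newtonian problem. Lieb~\cite{lieb} proved that
\begin{equation}
-\Delta u+u=2\big(|x|^{-1}*u^2\big)u \label{choq}
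\end{equation}
has a positive radial solution that minimizes $\int|\nabla u|^2-\int(|x|^{-1}*u^2)u^2$ at fixed $L^2(\mathbb R^3)$ norm. Define
\[
{\cal L}_-=-\Delta+1-2|x|^{-1}*u^2,\qquad {\cal L}_+h={\cal L}_-h-4u\,\big(|x|^{-1}*(uh)\big).
\]
Lenzmann~\cite{lenzmann} proved that ${\cal L}_+$ has no kernel on radial functions. Being $-\Delta+1$ plus a relatively compact operator, it is then an isomorphism from radial $H^2$ to radial $L^2$.

A standard consequence is that both ${\cal L}_\pm$ are coercive in $H^1$ on radial functions $L^2$-orthogonal to $u$. For ${\cal L}_-$ this holds because $u$ is its ground state. For ${\cal L}_+$, minimality gives nonnegativity on $u^\perp$. A null vector $h\perp u$ would have ${\cal L}_+h$ proportional to $u$. Since ${\cal L}_+(2u+x\cdot\nabla u)=-2u$, it would be a multiple of $2u+x\cdot\nabla u$. But $\langle u,2u+x\cdot\nabla u\rangle=\frac12\langle u,u\rangle\neq0$, so $h=0$.

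{\em Construction of the stars.} We bifurcate from $u$, as Stuart~\cite{stuart} and Rota Nodari~\cite{rota} did for the Einstein--Dirac system. Put $\xi=\epsilon r$, $\phi_0=\epsilon^2u_\epsilon(\xi)$, $b=1+\epsilon^2\hat b$ and $c=1+\epsilon^2\hat c$. With derivatives now taken in $\xi$, equations (\ref{static}), (\ref{constr}) and (\ref{cprime}) become
\begin{gather*}
-\nabla\cdot(c\nabla u_\epsilon)+c^{-1}\big(1+\hat b+\hat c+\epsilon^2\hat b\hat c\big)u_\epsilon=0,\\
\hat b+\int_\xi^\infty4\pi\tilde\xi\,b\,\big(\epsilon^2u_\epsilon'^2+\omega^2u_\epsilon^2/c^2\big)d\tilde\xi=0,\qquad
\hat c-\frac1\xi\int_0^\xi\big(\hat b-4\pi\tilde\xi^2b\,u_\epsilon^2\big)d\tilde\xi=0 .
\end{gather*}
For radial functions the $H^2$ norm controls $\sup\xi(u^2+u'^2)$ and $\int\xi(u^2+u'^2)\,d\xi$. The left sides therefore define a smooth map of $\epsilon^2$ and of the radial triple $(u_\epsilon,\hat b,\hat c)\in H^2\times W^{1,\infty}\times W^{1,\infty}$, with values in $L^2\times W^{1,\infty}\times W^{1,\infty}$.

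At $\epsilon=0$ the last two equations give $\hat b+\hat c=-2|x|^{-1}*u^2$, and the first is (\ref{choq}). Eliminating $\hat b$ and $\hat c$ from the linearized system leaves ${\cal L}_+$, which is invertible. The implicit function theorem gives solutions with $u_\epsilon=u+O(\epsilon^2)$. They are smooth by elliptic regularity, and decay exponentially because $\omega<1$. The operator in the first equation tends to ${\cal L}_-$, whose lowest eigenvalue $0$ is simple and isolated. So $u_\epsilon$ is its ground state and is positive.

{\em Positivity of $H$.} The massless field contributes $\int2\pi r^2c_0(\Pi_3^2+\Phi_3^2)\,dr$ to $H$, which is coercive. For the complex field, completing a square in (\ref{H}) gives
\begin{equation}
H=\int2\pi r^2\Big[c_0\Big|\delta\Pi+\frac{i\omega}{c_0}\delta\phi\Big|^2+c_0|\delta\phi'|^2+\Big(b_0-\frac{\omega^2}{c_0}\Big)|\delta\phi|^2-b_0\sigma_1I_1+\tfrac12b_0\sigma_0I_1^2\Big]dr. \label{H2}
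\end{equation}
Put $\delta\phi=\epsilon^2h(\xi)$ and $\delta\Pi+i\omega\,\delta\phi/c_0=\epsilon^3k(\xi)$, with $h=h_1+ih_2$. Then
\[
\epsilon^{-4}\sigma_1\to4uh_1\ \text{ in }L^1(\mathbb R^3),\qquad
\epsilon^{-2}I_1\to8\pi\int_\xi^\infty\tilde\xi\,uh_1\,d\tilde\xi\ \text{ in }L^\infty,
\]
uniformly for $(h,k)$ in the unit ball of $H^1\times L^2$. The last term of (\ref{H2}) contributes $O(\epsilon^5)$. With the same uniformity, Newton's theorem gives
\[
\epsilon^{-3}H\to\tfrac12\Big(\|k\|_{L^2}^2+\langle{\cal L}_+h_1,h_1\rangle+\langle{\cal L}_-h_2,h_2\rangle\Big).
\]
The two functionals that define $\cal T$, divided by $2\epsilon$, tend in norm to $\langle u,h_1\rangle$ and $\langle u,h_2\rangle$. The limiting form becomes coercive on the whole space when a large multiple of the squares of these two functionals is added. That property survives small perturbations, which proves (i).

{\em Continuation along the branch.} Along the path in (ii), $H$ and the two independent functionals defining $\cal T$ vary continuously in norm. So the stable members form an open set, and $H\ge0$ on $\cal T$ at any limit of stable members.

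The form (\ref{H2}) is the sum of a coercive form and a weakly continuous one. This is because $b_0-\omega^2/c_0\to1-\omega^2>0$ at infinity, and because $\zeta\mapsto I_1$ is compact into $L^\infty$ by the Arzel\`a--Ascoli theorem. If (\ref{coer}) failed at the limit, a sequence of unit vectors in $\cal T$ with $H\to0$ would therefore have a weak limit $\zeta\ne0$ with $H(\zeta)=0$. Then $H(\zeta,\cdot)$ is a combination of $Q_1$ and the inner product with $iz_0$. Since $H(\cdot,iz_0)=0$ and $Q_1(iz_0)=0$, the second coefficient vanishes, and $\zeta$ is a zero mode. This is excluded, so the stable members also form a closed set, and (ii) follows.

\section{Summary}
\label{sec:summary}

We have shown that an energetically stable boson star is nonlinearly stable under spherically symmetric perturbations of both the massive and the massless field. The perturbed star stays near equilibrium for all time and never collapses. This holds unconditionally for the stars of small mass constructed above, and along their branch up to the first zero mode. For oscillations of any size, a uniformly subcritical evolution with $|Q|>M_\infty$ keeps a core whose mass obeys (\ref{core}).

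Some parts of the numerical picture in~\cite{lai} remain unproved. We have not shown that a marginally subcritical evolution enters the neighbourhood covered by Theorem~\ref{th:stab}, so later collapse of a strongly oscillating star is not excluded. Nor have we shown that the oscillations decay. The identification of the first zero mode with the maximum mass still rests on numerical work.

\appendix

\section{Estimate for incoming radiation}
\label{app:ext}

Here we prove the following. Suppose that a solution on $[0,T]$ has $M\le\bar M$, $E(z(0))\le E_0$ and $1-2m/r\ge\nu$. Then for each $R_0>0$,
\begin{equation}
\int_{2R_0}^\infty|X(T,r)|^2dr\le C(\bar M,\nu,R_0,E_0). \label{ext}
\end{equation}
We use a weighted energy with a moving cutoff, in the tradition of Morawetz~\cite{morawetz} and of Martel and Merle~\cite{martel}. A direct version has errors of order $1/r$, which are not integrable in time along the cutoff. We remove them by a choice of null frame and by a lower-order correction to the energy current.

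Throughout, $r\ge R_0$, and the constants in $\lesssim$ and $O(\cdot)$ depend only on $\bar M$, $\nu$ and $R_0$. Let $\varrho=r^2(s+V)+|\phi|^2$. By (\ref{basic}),
\begin{equation}
\int\varrho\,dr\lesssim1,\qquad|\phi|\lesssim r^{-1/2},\qquad|P\psi|\lesssim1 . \label{rho}
\end{equation}

{\em The frame.} Define
\[
\chi=\int_r^\infty4\pi\tilde r\,\Pi\cdot\Phi\,d\tilde r,\qquad w=e^\chi/a,\qquad\beta=\alpha e^\chi=wb,\qquad\kappa=\alpha'/a+\dot\chi ,
\]
and the null vectors
\[
L=e^{\chi}\big(\alpha^{-1}\partial_t+a^{-1}\partial_r\big),\qquad\Lb=e^{-\chi}\big(\alpha^{-1}\partial_t-a^{-1}\partial_r\big).
\]
Since $2|\chi|\le I\lesssim1/r$, each of $a,b,c,w,\beta$ lies between positive constants and equals $1+O(1/r)$. By (\ref{mom}), $\chi'=-\dot a/\alpha$, which makes the frame parallel in the radial direction. From (\ref{wave})--(\ref{cprime}),
\[
\frac{\alpha'}{a}=\frac{bm}{r^2}+2\pi r(cs-bV),\qquad
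\partial_t(\Pi\cdot\Phi)=\tfrac12(cs)'+\tfrac12c's+\frac{2c}{r}|\Phi|^2-\tfrac12bV' .
\]
Therefore
\begin{align}
\kappa'&=(bm/r^2)'+2\pi(c-rc')s-8\pi c|\Phi|^2-2\pi(rb)'V\nonumber\\
&=-\frac{2bm}{r^3}+4\pi c\,(\Pi+\Phi)\cdot(\Pi-\Phi). \label{kappa}
\end{align}
As $\kappa$ vanishes at infinity, $\kappa=O(r^{-2})$. For a vector field $Z$ let $\dv Z=b^{-1}[\partial_t(bZ^t)+\partial_r(bZ^r)]$. Then $\dv\Lb=-\kappa/\beta$ and $\dv L=e^{2\chi}\kappa/\beta$, and both are $O(r^{-2})$.

{\em Transport equations.} Put $U=2m/r^3-4\pi V=O(r^{-2})$, and
\[
\Theta=(P+U)\psi,\qquad p=L\psi=wA,\qquad q=2wp'-e^{2\chi}\Theta .
\]
Note that $|p|^2+|\Theta|^2\lesssim\varrho$. Let $D=\partial_t-c\partial_r=\beta\Lb$. We have $Dw=(\kappa-c')w$, so (\ref{AB}) gives $Dp=\kappa p-\beta\Theta$. Differentiating in $r$,
\[
D(wp')=2\kappa wp'+w\kappa'p-w(\beta\Theta)' .
\]
The definitions also give $2w(\beta\Theta)'+D(e^{2\chi}\Theta)=\beta L\Theta+2\kappa e^{2\chi}\Theta$ and $L=2w\partial_r+e^{2\chi}\Lb$. Hence
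\begin{gather}
\Lb p=-P\psi-U\psi+\frac\kappa\beta p,\qquad Lp=q+e^{2\chi}\frac\kappa\beta p, \label{peq}\\
\Lb q=-Pp+\frac{2\kappa}\beta q+N,\qquad N=\Big(\frac{2\kappa'}b-U\Big)p-(LU)\psi . \label{qeq}
\end{gather}
By (\ref{flux}),
\[
LU=\frac{4\pi w}{r}\big(|\Pi+\Phi|^2/a^2+V\big)-\frac{6mw}{r^4}-8\pi w\,P\phi\cdot(\Pi+\Phi).
\]
So the outgoing derivative $\Pi-\Phi$ enters $N$ only linearly, through (\ref{kappa}). We use $r|\Pi\pm\Phi|\lesssim\sqrt\varrho$, together with $r|\Pi+\Phi|\lesssim1+|p|$, $|\psi|\lesssim\sqrt r$ and (\ref{rho}), to obtain
\begin{equation}
|N|\lesssim r^{-3/2}\sqrt\varrho\,\big(1+|p|^2\big). \label{N}
\end{equation}

{\em The current.} Let
\[
J=\big(|q|^2-|Pp|^2\big)\Lb+\big(|Pp|^2-|P\psi|^2\big)L .
\]
By (\ref{peq}) and (\ref{qeq}), the terms $q\cdot Pp$ and $p\cdot P\psi$ cancel in its divergence, leaving
\begin{equation}
\dv J=2q\cdot N+O(r^{-2})\big(|q|^2+\varrho\big). \label{divJ}
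\end{equation}
Let $F_0(y)$ be smooth and nondecreasing, equal to $0$ for $y\le1$ and to $1$ for $y\ge2$. Set
\[
F=F_0\big(r/R(t)\big)^2,\qquad R(t)=R_0\big[1+(T-t)/\tau\big]^{4/5}.
\]
Then $\dot F=vF'$ with $v=-r\dot R/R$. On the support of $F'$ we have $R\le r\le2R$ and $0\le v\le2|\dot R|$. We fix $\tau$, independently of $T$, so large that $v\le c/2$ there. Also $0\le F'\lesssim1/R$ and $|LF'|\lesssim R^{-2}$. The corrected current is
\[
{\cal J}=FJ-2F'\,(p\cdot P\psi)\,L .
\]
We have $b\Lb F=-\gamma_-F'$ and $bLF=\gamma_+F'$, where $\gamma_-=(c-v)/w$ and $\gamma_+=a^2w(c+v)$. Also $L(p\cdot P\psi)=q\cdot P\psi+|Pp|^2+O(r^{-2})\varrho$. It follows that
\begin{equation}
b\dv{\cal J}=Fb\dv J-F'\Big[\gamma_-|q|^2+2b\,q\cdot P\psi+\gamma_+|P\psi|^2+(2b-\gamma_--\gamma_+)|Pp|^2\Big]+O(R^{-2})\varrho . \label{divcal}
\end{equation}
On the support of $F'$, $\gamma_-$ is bounded below and $\gamma_\pm=1\pm v+O(1/R)$. The first three terms in the bracket add up to at least $(\gamma_+-b^2/\gamma_-)|P\psi|^2$. Moreover
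\[
\gamma_+-b^2/\gamma_-=O(v^2+1/R),\qquad2b-\gamma_--\gamma_+=O(1/R).
\]
The terms linear in $v$ have cancelled, which is the purpose of the correction. The last two terms of (\ref{divcal}) are thus bounded above by a constant times $(R^{-2}+\dot R^2/R)\varrho$.

{\em Integration.} Let $K(t)=\int F|q|^2dr$. Since $|p'|\lesssim|q|+\sqrt\varrho$,
\[
\sup_r\sqrt F\,|p|^2\le\int\Big(|(\sqrt F)'|\,|p|^2+2\sqrt F\,|p||p'|\Big)dr\lesssim1+\sqrt K .
\]
With (\ref{N}), (\ref{divJ}) and Cauchy--Schwarz, this gives $\int F|\dv J|\,dr\lesssim R^{-3/2}(1+K)$. On the other hand
\[
{\cal K}(t)\equiv\int b{\cal J}^t\,dr=\int\frac Fw|q|^2dr+O(1).
\]
For a suitable constant $C_2$, the quantity ${\cal K}+C_2$ is therefore comparable to $1+K$. Integrating (\ref{divcal}) over $r$ gives
\[
\dot{\cal K}\le C\big(R^{-3/2}+\dot R^2/R\big)({\cal K}+C_2).
\]
Both $R^{-3/2}$ and $\dot R^2/R$ are multiples of $[1+(T-t)/\tau]^{-6/5}$, whose integral over $[0,T]$ is at most $5\tau$. Gronwall's inequality yields $1+K(T)\lesssim1+K(0)$.

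It remains to pass between $q$ and $X$. We have $p'=wX+(w'/w)p$, where
\[
w'/w=-2\pi r|\Pi+\Phi|^2+a^2\big(m/r^2-2\pi rV\big)=O\big(1+|p|^2\big).
\]
On a half-line, an $L^2$ bound on either $q$ or $X$ bounds $p$ in $L^\infty$ by the Sobolev inequality, and hence bounds the other in $L^2$. So $K(0)$ is bounded in terms of $E_0$. Since $F(T,r)=1$ for $r\ge2R_0$, the bound on $K(T)$ gives (\ref{ext}).

\section{Estimate near the centre}
\label{app:int}

We now prove (\ref{E1}). Differentiating (\ref{AB}) gives
\begin{align}
\dot X-cX'&=S_X\equiv c'(2X-\Phi)+rc''(\Pi+\Phi)-(bP\psi)',\nonumber\\
\dot Y+cY'&=S_Y\equiv-c'(2Y+\Phi)-rc''(\Pi-\Phi)-(bP\psi)', \label{XY}
\end{align}
where, by (\ref{constr}) and (\ref{cprime}),
\begin{equation}
rc''=4\pi b\big[rs(1-4\pi r^2V)-(r^2V)'\big]-2c',\qquad(bP\psi)'=b\big[(1+4\pi r^2s)P\phi+rP\Phi\big]. \label{cpp}
\end{equation}
In this appendix $r\le r_1\le1$, and $C$ depends on $\bar M$ and $\nu$ but not on $r_1$. By (\ref{boot}) and (\ref{basic}) we have $rs\le r^{-1/2}$, $r|\phi|^2\le C$ and $m\le Cr^{3/2}$. Writing $b_1(t)=b(t,r_1)$, we also have $\nu e^{-8\pi}b_1\le c\le b\le b_1$. So $|c'|$, $|rc''|$ and $|(bP\psi)'|$ are at most $Cb_1r^{-1/2}$, and
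\begin{equation}
|S_X|+|S_Y|\le Cb_1r^{-1/2}\big(|X|+|Y|+\sqrt s+1\big). \label{source}
\end{equation}
Let ${\cal D}=\int_0^{r_1}r^{-1/2}(|X|^2+|Y|^2)\,dr$. By (\ref{avg}) and Hardy's inequality with weight $r^{-1/2}$, we have $\int_0^{r_1}r^{-1/2}s\,dr\le C{\cal D}$.

Let $f=1+\sqrt{r/r_1}$ on $[0,r_1/2]$, continued linearly to $f(r_1)=0$, and let $g=1-\frac12\sqrt{r/r_1}$. For ${\cal P}=\int_0^{r_1}(f|X|^2+g|Y|^2)\,dr$, equations (\ref{XY}) give
\[
\dot{\cal P}=\Big[cf|X|^2-cg|Y|^2\Big]_0^{r_1}+\int_0^{r_1}\Big[-(cf)'|X|^2+(cg)'|Y|^2+2fX\cdot S_X+2gY\cdot S_Y\Big]dr .
\]
The boundary term vanishes at $r=0$, where $X=Y$ and $f=g$, and it is nonpositive at $r_1$. Both $-g'$ and, on $[0,r_1/2]$, $f'$ are at least $1/(4\sqrt{rr_1})$. On $[r_1/2,r_1]$ we bound the integral of $|X|^2$ by (\ref{ext}) with $R_0=r_1/4$. Using (\ref{source}) we find
\[
\dot{\cal P}\le b_1\Big[-\Big(\frac{\nu e^{-8\pi}}{4\sqrt{r_1}}-C\Big){\cal D}+C_3\Big],\qquad C_3=C_3(\bar M,\nu,r_1,E_0).
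\]
Choose $r_*$ so that the quantity in parentheses is at least $1$ for $r_1\le r_*$. Since ${\cal D}\ge{\cal P}/2$, we get $\dot{\cal P}\le b_1(C_3-{\cal P}/2)$, and hence ${\cal P}(t)\le\max(2E_0,2C_3)$. Together with (\ref{ext}) this proves (\ref{E1}).

\section{Local existence and continuation}
\label{app:loc}

The local theory is of standard type (see~\cite{majda}, and~\cite{malec} for a single field in this gauge). We record the estimates that it requires. In Cartesian coordinates, (\ref{wave}) is a symmetric hyperbolic system for $\phi$ and $W=(\Pi,\nabla\phi)$, with coefficients $b$ and $c$. Let
\[
\Lambda=\|z\|+\sup\big[(1+r)(|W|+|P\phi|)+|\phi|\big],\qquad n_k=\|\phi\|_{H^k}+\|W\|_{H^k},\quad k\ge3 .
\]
For radial functions $\Lambda\le Cn_3$. The coefficients are one derivative smoother than $W$:
\[
\|(\nabla b,\nabla c)\|_{L^\infty}\le C(\Lambda),\qquad\|(\nabla b,\nabla c)\|_{H^k}\le C_k(\Lambda)\,n_k .
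\]
For $r\ge1$ this follows from (\ref{constr}), (\ref{cprime}) and the one-dimensional Moser inequalities, applied to $r\Pi$, $r\Phi$ and $P\psi$. For $r\le2$ one uses $\nabla b=4\pi bs\,x$ and $c(x)=\int_0^1[b(1-4\pi r^2V)](\lambda x)\,d\lambda$. This average is bounded in $L^2$ on derivatives of order $j\ge1$, because $\int_0^1\lambda^{j-3/2}d\lambda<\infty$.

By (\ref{bm}) and (\ref{cprime}), on sets where $n_3$ is bounded, $b,c\in L^\infty$ and $\nabla c\in L^2$ are Lipschitz functions of $z$ in the energy norm. The usual iteration therefore gives a unique local solution, whose norms $n_k$ grow at most exponentially at a rate $C_k(\Lambda)$. The solution continues as long as $\Lambda$ is bounded and $1-2m/r$ is bounded away from zero.

Now assume the hypotheses of Proposition~\ref{prop}, with $T<\infty$. By (\ref{E1}) and (\ref{avg}), $rs$ is bounded for $r\le r_1$. With (\ref{basic}), this bounds $\phi$, $m/r^2$ and $c'$ everywhere. We integrate (\ref{AB}) along the characteristics, reflecting at the origin, and find that $A$ and $B$ are bounded on $[0,T)$. Hence so is $r\sqrt s$.

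Equation (\ref{cpp}) now bounds $rc''$ and $(bP\psi)'$ for all $r$. By (\ref{avg}), the sources in (\ref{XY}) are at most a constant times $1+\sup_r(|X|+|Y|)$. A second integration along the characteristics bounds $X$ and $Y$ on $[0,T)$, and (\ref{avg}) then bounds $s$. Thus $\Lambda$ stays bounded and the solution extends beyond $T$. This completes the proof of Proposition~\ref{prop}.

\end{document}
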